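# Quotients of symmetric planar maps of arbitrary girth, and their scaling limits

Claude

*Autonomous unpublished manuscript*

**Abstract.** Albenque, Fusy and Poulalhon found a non-classical quotient that maps symmetric simple triangulations and quadrangulations bijectively to edge-marked ones. We construct such a quotient for every girth or irreducibility constraint and for arbitrary face degrees. For large random maps with bounded face degrees, we prove that it is asymptotically isometric to the classical quotient. Both quotients converge to the Brownian sphere, and the symmetric map converges to a cyclic branched cover of it. We also prove that the Brownian sphere is the scaling limit of random planar maps with bounded face degrees under any such constraint. This includes $p$-angulations of girth at least $g$ for all $3\le g\le p$, and 4-connected triangulations.

## 1. Introduction

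### 1.1 Previous results

Theorems 2.4 and 2.5 of [AFP] give bijections between 2-symmetric simple quadrangulations (resp. 3-symmetric simple triangulations) and simple quadrangulations (resp. triangulations) with a marked edge. That paper also computes the generating function of one distance, from the centre to the boundary, in six families of symmetric triangular and quadrangular dissections.

Maps of arbitrary girth were counted by Bernardi and Fusy [BF]. Irreducible maps were counted by Bouttier and Guitter [BG14], using slices.

Without constraints on cycles, convergence to the Brownian sphere is due to Le Gall [LG13] and Miermont [Mi], and to Addario-Berry and Albenque [AA21] for general odd face degrees. Among the constrained families studied here, it was known, to my knowledge, in three cases:

- simple triangulations [AA17];
- simple quadrangulations [AA17];
- irreducible quadrangulations, of the sphere or of the hexagon (Fleurat [Fl]).

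Stufler [St] recently treated non-separable maps. He lists simple $p$-angulations with $p\ge5$ among possible future applications of his method.

### 1.2 New results

Fix $d\ge2$. A planar map is *irreducible* (or $d$-irreducible) if every cycle of length at most $d$ is the contour of a face of degree $d$. Forbidding faces of degree $d$ gives the maps of girth at least $d+1$. Throughout, unmarked inner faces have degree at least 3.

A *dissection of the $h$-gon* is a plane map whose outer contour is a cycle of length $h$. It is *$k$-symmetric* if it is invariant under a rotation of order $k$ about an inner vertex, its centre. Write $\Sigma/\mathbb Z_k$ for the classical quotient by this rotation, and $\operatorname{rad}\Sigma$ for the distance from the centre to the boundary.

**Theorem 1.** Let $\eta\in\{1,2\}$ and $\eta k>d$. If $\eta=2$, assume that $d$ and all face degrees are even. There is an explicit bijection $\Phi$ between

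- $k$-symmetric irreducible dissections of the $\eta k$-gon with $kn_j$ inner faces of degree $j$, for each $j$, and
- irreducible dissections of the $(d+\eta)$-gon with a marked inner face of degree $d$ and $n_j$ other inner faces of degree $j$, for each $j$.

A marked face of degree 2 is an opened edge. So the two theorems of [AFP] are the cases $(d,\eta,k)=(2,2,2)$ with quadrangles and $(2,1,3)$ with triangles. Our bijection cuts along geodesics, whereas theirs cuts along paths of an orientation.

Now fix nonnegative weights $(x_j)_{j\ge\max(d,3)}$ with finite nonempty support. The weight of a map is $\prod_f x_{\deg f}$, over its unmarked inner faces unless stated otherwise. Put $\eta=2$ if the support consists of even integers, and $\eta=1$ otherwise. When $\eta=2$ we take $d$ even. This loses nothing, since for bipartite maps an odd $d$ can be replaced by $d-1$ with $x_{d-1}=0$.

Let $\mathbf e$ be a normalized Brownian excursion. Given $\mathbf e$, let $Z$ be the continuous centred Gaussian process with covariance $\min_{[t,t']}\mathbf e$. Let $D_k$ be the largest pseudometric $D$ on $[0,1]\times\mathbb Z_k$ such that

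1. $D((t,\alpha),(t',\alpha))=0$ if $\mathbf e_t=\mathbf e_{t'}=\min_{[t,t']}\mathbf e$;
2. $D((t,\alpha),(t',\alpha))\le Z_t+Z_{t'}-2\min_{[t,t']}Z$ for $t\le t'$;
3. $D((t,\alpha),(t',\alpha+1))\le Z_t+Z_{t'}-2\min_{[t,1]\cup[0,t']}Z$ for all $t,t'$.

Let $\mathbf S_k$ be the quotient metric space, equipped with the image of the uniform probability measure. Then $\mathbf S_1$ is the Brownian sphere. The space $\mathbf S_k$ consists of $k$ copies of a Brownian slice [LG13, BM] glued cyclically. It is a $k$-fold cover of $\mathbf S_1$ branched at two *poles*, the images of $0$ and of $\operatorname{argmin}Z$.

For a map $M$, let $[M]_n$ be its vertex set with the uniform probability measure and the graph distance divided by $cn^{1/4}$. The constant $c>0$ is given by (3) below and depends only on $d$ and the weights. Convergence of spaces is in the Gromov–Hausdorff–Prokhorov (GHP) sense, along the values of $n$ for which the model exists.

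**Theorem 2.** Let $\eta k>d$. Let $\Sigma_n$ be a $k$-symmetric irreducible dissection of the $\eta k$-gon with $kn+1$ vertices, chosen with probability proportional to the weight of $\Sigma_n/\mathbb Z_k$. Then, jointly in law,
$$\Big([\Sigma_n]_n,\ [\Sigma_n/\mathbb Z_k]_n,\ [\Phi(\Sigma_n)]_n,\ \frac{\operatorname{rad}\Sigma_n}{cn^{1/4}}\Big)\longrightarrow(\mathbf S_k,\ \mathbf S_1,\ \mathbf S_1,\ -\min Z).$$
The two quotients are gluings of the same sector of $\Sigma_n$, and the resulting correspondence between their vertices has distortion $o(n^{1/4})$ in probability.

**Theorem 3.** Let $M_n$ be a rooted irreducible map of the sphere with $n$ vertices, chosen with probability proportional to $\prod_f x_{\deg f}$ over all faces. Then $[M_n]_n\to\mathbf S_1$ in law. The same holds if the root face is unweighted and has a fixed degree greater than $d$.

For example, uniform 4-connected triangulations with $n$ vertices, with distances divided by $(8n/3)^{1/4}$, converge to the Brownian sphere.

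Theorem 1 is a short deduction from the slice theory of [BG14]. The main work lies in Theorems 2 and 3. The classical quotient has controllable distances, but it has short cycles around its centre, so the centre cannot be resampled. Gluing the sector with a shift removes these cycles. We show that the shift is metrically negligible and then apply Le Gall's re-rooting argument [LG13, §8].

We use two facts about the Brownian sphere.

**(B1)** If $U,V$ are uniform on $[0,1]$, independent of each other and of $(\mathbf e,Z)$, then $D_1(U,V)$ has the law of $-\min Z$ [LG13, Cor. 7.3].

**(B2)** $\mathbf S_1$ is almost surely homeomorphic to the sphere [LP, LG13].

The symbols $o_P$ and $O_P$ denote bounds in probability.

## 2. Slices and the quotient

### 2.1 Results of Bouttier and Guitter

For $g\ge0$, a *$g$-slice* is a plane map whose outer contour is a cycle made of

- a *base* edge $AB$;
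- a *right side* of length $p\ge0$, from $B$ to an *apex* $O$;
- a *left side* of length $p+g$, from $A$ to $O$.

After deletion of the base, the left side must be a geodesic, and the right side must be the only geodesic from $B$ to $O$. We call $g$ the *gap* or *type*; the index used in [BG14] is $g-1$. A slice is irreducible if every cycle of length at most $d$ is the contour of an inner face of degree $d$.

There are also two one-edge slices: $\oplus$, with $O=B$ and gap $1$, and $\ominus$, with $O=A$ and gap $-1$. The *elementary* slices are $\oplus$, $\ominus$, the 0-slices and the 1-slices.

When gluing slices, we prolong both sides by a common infinite path attached at the apex, and remove the common tail afterwards. To *concatenate* elementary slices, glue the right side of each to the left side of the next, starting from the bases. To *wrap* them, also glue together the two sides of the concatenation, starting from the bases. If the total gap is $s\ne0$, then $|s|$ edges next to the apex remain unmatched and bound a new face.

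An *annulus* is a map with two distinct marked faces, a rooted outer face and a central face. A cycle is *separating* if it separates them. The annulus is *tight* if the central contour is a shortest separating cycle, and *strictly tight* if it is the only shortest one.

**(W) Wrapping** ([BG12]; [BG14, §§7, 9.3]; see also [Bo, Ch. 2]). Wrapping is a bijection from sequences of $h$ elementary slices with total gap $s$ onto the following maps of outer degree $h$:

- rooted maps with a marked vertex (the apex), if $s=0$;
- tight annuli of central degree $s$, if $s>0$;
- strictly tight annuli of central degree $-s$, if $s<0$.

A cyclic shift of the sequence moves the root. For $s\ne0$, the universal cover of the annulus is the periodic concatenation.

**(D) Decomposition** ([BG14, §5]; see [BGM, §2.2] for the bipartite case). For $0\le g\le d+1$, the following rules, applied to irreducible slices, produce exactly the irreducible $g$-slices, each once.

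- *Face rule* ($g\in\{d,d+1\}$). Concatenate $j-1$ elementary slices of total gap $g$, and add a base edge that closes a face of degree $j$.
- *Vertex rule* ($g\le d-1$). Take a composition $g+1=m_1+\dots+m_h$ and $(m_i+1)$-slices $\sigma_i$. For $i<h$, glue the base and right side of $\sigma_i$ onto the left side of $\sigma_{i+1}$, so that all the vertices $A_i$ merge into the new vertex $B$. The left side of $\sigma_1$ becomes the new base followed by the new left side. The base and right side of $\sigma_h$ become the new right side.
- *Single face* ($g=d-1$). Take the $d$-gon, with $O=B$.

### 2.2 Gluing

**Lemma 4.** Let a graph be the union of subgraphs $H,H'$ with intersection $\Gamma$, where $H'$ has girth at least $d$. Suppose that every path in $H$ meeting $\Gamma$ exactly in its two distinct endpoints is strictly longer than some path in $\Gamma$ with these endpoints. Then every cycle of length at most $d$ lies in $H$ or in $H'$.

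*Proof.* Otherwise, replace each excursion of the cycle in $H\setminus\Gamma$ by a shorter path in $\Gamma$. This gives a closed walk in $H'$ of length less than $d$ that uses some edge outside $\Gamma$ exactly once. It therefore contains a cycle, a contradiction. ∎

The hypothesis on $H$ holds in two situations.

- $\Gamma$ is a unique geodesic of $H$. Hence concatenations of irreducible elementary slices are irreducible.
- $\Gamma$ is a cycle bounding a marked face of an annulus $H$, and every other separating cycle that meets $\Gamma$ is longer. Indeed, an excursion forms a separating cycle with one arc of $\Gamma$, so it is longer than the other arc.

Call an annulus *admissible* if it has girth at least $d$ and every non-separating $d$-cycle bounds an unmarked face.

**Lemma 5.** If $|s|\ge d$, a wrapped sequence is admissible if and only if all its slices are irreducible.

*Proof.* Suppose the slices are irreducible. Separating cycles have length at least $|s|$. Non-separating cycles lift to the periodic concatenation, which is irreducible.

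Conversely, a cycle of length at most $d$ in a slice projects to a contractible non-backtracking closed walk. This walk contains a cycle, so by admissibility it is itself a $d$-cycle and bounds an unmarked face. The same then holds for its lift. ∎

### 2.3 Proof of Theorem 1

We put both families in bijection with the irreducible $(\eta-1)$-slices $\tau$ that have $n_j$ inner faces of degree $j$. Such a slice has $p\ge1$, since otherwise its outer contour would have length at most 2.

*Symmetric dissections.* The classical quotient identifies $k$-symmetric dissections of the $\eta k$-gon with dissections of the $\eta$-gon having a marked inner vertex. If $\eta=2$, root the quotient at the outer vertex farther from the marked one. By (W), these quotients are the wraps of $(\tau)$ if $\eta=1$, and of $(\tau,\ominus)$ if $\eta=2$, where $\tau$ is an $(\eta-1)$-slice with $p\ge1$. The symmetric dissection $\Sigma$ is the wrap of $k$ repetitions of this sequence, and $\operatorname{rad}\Sigma=p$.

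Since $k\ge2$, the slice $\tau$ embeds in $\Sigma$. So $\tau$ is irreducible if $\Sigma$ is.

Conversely, suppose $\tau$ is irreducible. A cycle of $\Sigma$ strictly enclosing the centre projects to a closed walk of winding number $\pm k$. This walk decomposes into at least $k$ cycles, each of length at least $\eta$, so its length exceeds $d$. Every other cycle lifts to a concatenation of copies of the sequence, which is irreducible. Thus $\Sigma$ is irreducible.

*Marked dissections.* An annulus of outer degree $d+\eta$ and central degree $d$ is irreducible exactly when it is admissible and strictly tight. By (W) and Lemma 5, these annuli are the wraps of $d+\eta$ irreducible elementary slices of total gap $-d$.

When $\eta=2$ there are no 0-slices, by parity. So in both cases exactly one slice differs from $\ominus$, and its gap is $\eta-1$. Exactly one rooting puts this slice first.

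If the outer contour is not a cycle, it contains a shorter cycle, which must bound a face of degree $d$. The remaining $\eta$ edge-sides cannot enclose another face. So this happens exactly when there is no unmarked inner face, that is, when the special slice is $\oplus$.

The required bijection is therefore
$$\Phi(\Sigma)=\text{wrap of }(\tau,\ominus,\dots,\ominus),\qquad\text{with }d+\eta-1\text{ copies of }\ominus.\qquad∎$$

For $\eta=2$, the correspondence between marked maps and single slices is also noted in [BGM, §2.1].

## 3. The labelled tree of a slice

From now on, all slices are irreducible and have positive weight.

### 3.1 Sizes, labels and types

Iterating (D) encodes a slice by a plane tree with bounded degrees. The nodes are slices, and the leaves are copies of $\oplus$, $\ominus$ and the $d$-gon. Each inner face is created at one node and is incident to the base of that node. The bases of adjacent nodes are at bounded distance in the map.

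The *size* $|\sigma|$ is the number of vertices not on the left side. These vertices correspond to the vertex-rule nodes and the leaves $\ominus$, each node contributing its vertex $B$. Euler's formula gives, for a $g$-slice,
$$|\sigma|=\tfrac12\sum_f(\deg f-2)-\tfrac12(g-1).\tag{1}$$
The number of vertices of a wrap is the total size plus a constant depending only on $s$.

Give $A$ and $B$ *heights* $a$ and $b=a-g$, and let heights decrease by one at each step along the sides. Write $\ell(i)$ and $r(i)$ for the vertices at height $i$ on the prolonged left and right sides, and $o=b-p$ for the height of the apex. Pass heights to the children so that they agree along all the gluings in (D). The *label* of a node is $(a+b)/2$. We do not claim that labels are exact distances.

Let $\mu_i$ be the gap of the $i$-th child in the face rule, and let $\mu_i=m_i$ in the vertex rule. The vertex $A_i$ has height $a-\sum_{l<i}\mu_l$ in the first case and $a+1-\sum_{l<i}\mu_l$ in the second. In both cases,
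$$\text{label of child }i-\text{label of parent}=\tfrac12\Big(\sum_{l>i}\mu_l-\sum_{l<i}\mu_l\Big).\tag{2}$$
Hence **reversing all lists of children preserves weight and size, and negates all label increments.**

Put $\gamma=\eta+1$. Call a type *present* if some slice has that type. Let $W_g(z)$ be the weighted generating function of $g$-slices by size, and write $W=W_\gamma$.

**Lemma 6.**

(a) Types $1$ and $\gamma$ are present.

(b) A node of any present type can have a descendant of type $\gamma$. A node of type $\gamma$ can have a descendant of any present type $g\ge2$.

(c) A node of type $\gamma$ can have two descendants of type $\gamma$ with different labels, neither being an ancestor of the other.

*Proof.* (a) If $x_j>0$, some type in $\{d-1,d,d+1\}$ with the parity of $j-1$ is present: use the single face, or the face rule with one-edge slices. One-part compositions then give all smaller types of that parity. If $\eta=2$, this gives types 1 and 3, and only odd types are present. If $\eta=1$, an odd $j$ gives type 2, and the composition $(1,1)$ gives type 1.

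(b) For $g\le d-1$, use the composition $(\eta,\dots,\eta)$. A face rule involves at least two slices of gap 1, and these can be taken to be 1-slices. This proves the first claim.

For the second, type $g$ can be the only child of type $g-2$. It remains to reach type 3 from type 2 when $\eta=1$ and type 3 is present. Use the composition $(2,1)$ if $d\ge3$, and pass through type 1 if $d=2$.

(c) If $d\ge3$, use $(1,1,1)$ or $(2,2)$. If $d=2$, use a face rule with two adjacent identical 1-slices. ∎

By (1), the radius of convergence $\rho$ of $W$ is positive. By (c), $W$ is an infinite series and dominates $\kappa z^eW^2$ coefficientwise for some $\kappa>0$ and $e\ge0$. Hence $\rho<\infty$ and $W(\rho)<\infty$. By (b) and the vertex rule, all the $W_g(\rho)$ are finite.

Let $q$ be the greatest common divisor of the differences of sizes of $\gamma$-slices. The sizes of each type lie in one residue class modulo $q$. This is clear for types that occur inside $\gamma$-slices, and it follows for type 0 because $W_0=zW_2$.

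The only remaining case is type 1 with $d\ge3$. Here we can append a $\gamma$-slice $\sigma$ to the list of children of a 1-slice $\tau$. This produces, injectively, a $\gamma$-slice of size $|\tau|+|\sigma|$, and it never produces a smallest one. Therefore

> **(P)** If $d\ge3$, then $W_1$ is a series in $z^q$ and $W_1(\rho)<1$.

### 3.2 Blocks

Give a $g$-slice $\sigma$ probability $\text{weight}(\sigma)\rho^{|\sigma|}/W_g(\rho)$. Its tree is then an almost surely finite multitype Galton–Watson tree. On the types that occur in $\gamma$-slices, the mean matrix is irreducible by Lemma 6(b) and has spectral radius at most 1. Deleting type $\gamma$ makes the spectral radius less than 1.

Cut the tree of a $\gamma$-slice at its nodes of type $\gamma$. The pieces, called *blocks*, are i.i.d. and form a monotype Galton–Watson tree. The number of nodes in a block has an exponential moment.

For a block, let $\xi$ be its number of child blocks and $w$ its contribution to the size. Let $Y_1,\dots,Y_\xi$ be the labels of the roots of its child blocks, relative to its own root. The function $f(z)=W(\rho z)/W(\rho)$ satisfies
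$$f(z)=\mathbb E[z^wf(z)^\xi].$$
We have $\mathbb E\xi\le1$. Strict inequality would continue $f$ analytically through $z=1$, contradicting Pringsheim's theorem. So $\mathbb E\xi=1$.

By the reversal symmetry, $\mathbb E\sum_iY_i=0$. Set
$$m=\mathbb Ew,\qquad v=\operatorname{Var}\xi,\qquad\beta^2=\mathbb E\sum_iY_i^2,\qquad c=\Big(\frac{4\beta^4}{mv}\Big)^{1/4}.\tag{3}$$
These are positive by Lemma 6(c) and (1). The rules (D) and formula (2) give the following values. The first three agree with [AA17, Fl].

| family | equation | $m$ | $v$ | $\beta^2$ | $c^4$ |
|---|---|---|---|---|---|
| simple triangulations | $W=(1+zW^2)^2$ | 1/2 | 3/2 | 1/2 | 4/3 |
| simple quadrangulations | $W=(1+zW)^3$ | 1 | 2/3 | 2/3 | 8/3 |
| 4-irreducible quadrangulations | $W=1+zW^2$ | 1/2 | 1 | 1 | 8 |
| 4-connected triangulations | $W=1+zW^3$ | 1/3 | 2 | 2/3 | 8/3 |

To avoid periodicity of $\xi$, from now on we cut at each non-root node of type $\gamma$ only with probability $1/2$, independently. Then $\mathbb P(\xi=1)>0$. Criticality, centring and exponential moments persist. Conditioning on the first old block gives $m'=m+m'/2$ for the new mean size, and likewise for $v$ and $\beta^2$. All three double, so $c$ is unchanged. We keep the same notation for the new blocks.

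At $z=1$, the equation for $f$ has a square-root singularity, with $1-f(z)\sim\sqrt{2m(1-z)/v}$. At a point of the unit circle with $z^q\ne1$ we have $|f(z)|<1$, so the implicit function theorem continues $f$ analytically there. Singularity analysis [FS, Ch. VI–VII] gives, on the residue class of possible sizes,
$$\mathbb P(|\sigma|=n)\sim q\sqrt{\frac m{2\pi v}}\;n^{-3/2}.\tag{4}$$
Let $\sigma_n$ be a $\gamma$-slice conditioned to have size $n$, with root label 0.

A *word* over $\{\ominus,\oplus,0,1\}$ prescribes the kinds of a sequence of elementary slices. We use only present types. Words with no letter 0 or 1 have bounded size and will be ignored in limits.

**Lemma 7.** Fix a word containing a letter 0 or 1. The sequences of total size $n$ have total weight asymptotic to $C\rho^{-n}n^{-3/2}$ on one residue class modulo $q$, with $C>0$, and zero elsewhere.

Choose such a sequence proportionally to its weight. With probability tending to one, its forest contains a maximal subtree of type $\gamma$ and size $n-O_P(1)$, the *giant*. The rest of the forest is a tight family of finite configurations, and each fixed possible value of it has probability bounded away from zero for large $n$. Given that value, the giant has the law of $\sigma_{n'}$, where $n'$ is its size.

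*Proof.* Sample the slices independently. The part of the forest before the first nodes of type $\gamma$ has exponential tails. Let $u$ be its size, and $y$ the number of $\gamma$-subtrees attached to it. These subtrees have i.i.d. sizes $S_1,S_2,\dots$, and $\mathbb P(y\ge1)>0$.

If the total size is $n$ and $u\le n/2$, the largest subtree has size at least $n/(2y)$. By (4), the probability that the total size is $n$ and that at least $K$ of it lies outside the largest subtree is at most
$$C'n^{-3/2}\,\mathbb E\big[y^{5/2};\ u+S_1+\dots+S_{y-1}\ge K\big]+\mathbb P(u>n/2).$$
The expectation tends to 0 as $K\to\infty$.

By (1), there are finitely many remainders of each size $i$. For large $n$, each contributes a fixed positive multiple of $\mathbb P(|\sigma|=n-i)$. All the claims now follow from (4). ∎

### 3.3 Convergence to the Brownian snake

We use [ADGM, Theorem 1.1] in the following special case. Take a critical aperiodic Galton–Watson tree with offspring variance $v>0$, conditioned on having $N$ nodes. Suppose the displacement vectors at different nodes are independent, with laws depending only on the number of children. Suppose that $\mathbb E\sum Y_i=0$ and $\mathbb E\sum Y_i^2=\beta^2$, and that $\xi$ and $\max|Y_i|$ have exponential moments. Then the contour height process divided by $2\sqrt{N/v}$, and the contour label process divided by $\beta(4N/v)^{1/4}$, converge jointly in law to $(\mathbf e,Z)$ for the uniform topology.

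Let $C_n(t)$ and $\Lambda_n(t)$, for $0\le t\le1$, be the contour height and label processes of the block tree of $\sigma_n$.

**Proposition 8.** In law, for the uniform topology,
$$\Big(\frac{C_n}{2\sqrt{n/(mv)}},\ \frac{\Lambda_n}{cn^{1/4}}\Big)\longrightarrow(\mathbf e,Z).$$
There are $n/m+o_P(n)$ blocks, and the largest has $O_P(\log n)$ nodes. Uniformly in $i$, the first $i$ blocks in depth-first order have total size $mi+o_P(n)$ and contain $\phi_ji+o_P(n)$ faces of degree $j$. Here $\phi_j>0$ whenever $x_j>0$.

*Proof.* The statements about blocks follow from Cramér's bounds, since by (4) the conditioning event has polynomially small probability. The positivity of $\phi_j$ follows from Lemma 6 and its proof.

For the convergence, we compare two conditionings by absolute continuity, in the manner of [Ko]. Let $S$ be the size and $T$ the number of blocks of the unconditioned tree. Put $N=\lfloor n/m\rfloor$, fix $0<\delta<1$, and put $i=\lfloor(1-\delta)N\rfloor$.

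Reveal the first $i$ blocks. Let $u$ be their total size and $h$ the number of subtrees still to be explored. On $\{T>i\}$, the laws of the revealed blocks given $S=n$ and given $T=N$ have respective densities
$$\frac{\mathbb P(S_1+\dots+S_h=n-u)}{\mathbb P(S=n)}\qquad\text{and}\qquad\frac{\mathbb P(T_1+\dots+T_h=N-i)}{\mathbb P(T=N)},\tag{5}$$
where the $S_l$ and $T_l$ are i.i.d. copies of $S$ and $T$.

Given $T=N$, the ratio $h/\sqrt N$ converges in law to a positive variable, by the classical convergence of the Łukasiewicz path. Also $(n-u)/m=N-i+o_P(n)$. The integer $n-u$ lies in the residue class of $S_1+\dots+S_h$, because every completion of the tree has size congruent to $n$ modulo $q$.

We have $\mathbb P(T=N)\sim(2\pi v)^{-1/2}N^{-3/2}$. By (4), the ratio of the denominators in (5) tends to $q/m$. Moreover, $S/m$ and $T$ have equivalent tails, so they are attracted to the same positive $1/2$-stable law. Their lattice spans are $q/m$ and 1. By Gnedenko's local limit theorem, the ratio of the numerators also tends to $q/m$, in probability.

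The two laws of the revealed blocks are therefore at total variation distance $o(1)$. The cited theorem now gives the convergence on every interval $[0,t]$ with $t<1$. By the reversal symmetry, the two rescaled processes on $[t,1]$ are uniformly small in probability as $t\to1$. ∎

## 4. Distances

Let $\sigma'$ denote the slice $\sigma$ with its base deleted. This changes distances by $O(1)$, because faces have bounded degree. Define two gluings, making each identification whenever both vertices belong to $\sigma$.

- $G_k(\sigma)$ consists of copies of $\sigma'$ indexed by $\mathbb Z_k$, with $r(i)$ in copy $\alpha$ identified with $\ell(i)$ in copy $\alpha+1$.
- $G^{[s]}(\sigma)$ is $\sigma'$ with $r(i)$ identified with $\ell(i+s)$. Thus $G^{[0]}=G_1$.

Both $\ell(i)$ and $r(i)$ are at distance $i-o$ from the apex in $\sigma'$. So in $G_1(\sigma)$, the distance from $B$ to the apex is the length $p(\sigma)$ of the right side.

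### 4.1 Upper bounds

To a time $t\in[0,1]$, associate the vertex $A$ of the root of the block visited at time $t$. Graph distance in $G_k(\sigma_n)$, divided by $cn^{1/4}$, then defines a pseudometric $D_{n,k}$ on $[0,1]\times\mathbb Z_k$.

**Lemma 9.**

(a) Jointly with Proposition 8, $p(\sigma_n)/(cn^{1/4})\to-\min Z$. Also $\operatorname{diam}\sigma_n'=O_P(n^{1/4})$.

(b) Every subsequence has a further subsequence along which $D_{n,k}$ converges in law, uniformly and jointly with Proposition 8, to a continuous pseudometric $D\le D_k$. Along it, $[G_k(\sigma_n)]_n$ converges to the quotient of $[0,1]\times\mathbb Z_k$ by $D$.

*Proof.* Walk around the full decomposition tree. Record the prolonged left side of each node on entering it, and its prolonged right side on leaving it. This gives paths $P_0,\dots,P_J$ in $\sigma_n$ with its tail. Their starting heights $h_0,\dots,h_J$ are within $O(1)$ of the corresponding labels. The paths $P_0$ and $P_J$ are the sides of $\sigma_n$.

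By (D), consecutive paths agree at every height where both are defined. This includes the two sides of a leaf, since one of them starts at the apex. Hence
$$P_l\text{ and }P_{l'}\text{ agree at all heights at most }\min(h_l,\dots,h_{l'}).\tag{6}$$
In particular $o\ge\min_lh_l$. Conversely, each $P_l$ starts in $\sigma_n$ and runs out along the tail, so $h_l\ge o$. Thus $o=\min_lh_l$, which gives the first claim.

By (6), the starting points of $P_l$ and $P_{l'}$ are at distance at most
$$h_l+h_{l'}-2\min(h_l,\dots,h_{l'}).$$
Also by (6), $P_l$ meets the left side at height $\min(h_0,\dots,h_l)$ and the right side at height $\min(h_l,\dots,h_J)$.

Replacing nodes by the roots of their blocks costs $O_P(\log n)$ in labels and in distances. So $D_{n,k}$ satisfies conditions 2 and 3 in the definition of $D_k$, with $\Lambda_n/(cn^{1/4})$ in place of $Z$ and a uniform error $o_P(1)$. Condition 2 already holds for distances in $\sigma_n'$. Every vertex lies on an inner face, hence within $O_P(\log n)$ of the base of a block root. This gives the diameter bound and the asymptotic equicontinuity of $D_{n,k}$.

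Take a subsequential limit $D$, with almost sure convergence by Skorokhod representation. It satisfies conditions 2 and 3. We check condition 1 as in [LG07]. If $\mathbf e_t=\mathbf e_{t'}$ and $\mathbf e>\mathbf e_t$ on $(t,t')$, there are times converging to $t$ and $t'$ at which the contour visits the same block. So the distance vanishes. The general case follows from the triangle inequality, since the local minima of $\mathbf e$ are distinct. Hence $D\le D_k$.

Finally, by Proposition 8, a uniform vertex can be coupled with a uniform time so that its block is visited within time $o_P(1)$ of it. The $O_P(n^{1/4})$ vertices of the left side are negligible. This gives the GHP convergence. ∎

### 4.2 The shift is negligible

The error caused by a shift is bounded by a winding number, an idea that appears in [AA17]. We control it by counting short separating cycles. Let $\nu_L(\sigma)$ be the number of vertices of the left side that lie within distance $L$ of the right side in $\sigma'$.

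**Lemma 10.** For each fixed $L$, $\ \sup_n\mathbb E\,\nu_L(\sigma_n)<\infty$.

*Proof.* The vertex rule with the one-part composition $(\eta)$ turns $\sigma_n$ into an $(\eta-1)$-slice $\tau$, by moving the base. Let $M$ be the wrap of $(\tau,\ominus,\dots,\ominus)$ from Theorem 1. It is admissible, it determines $\sigma_n$, and in it $r(i)$ is identified with $\ell(i-d)$.

Suppose $\ell(i)$ is within distance $L$ of $r(i')$ in $\sigma_n'$, with $i\ge o+L+d$. Then $|i-i'|\le L$. Follow a shortest path from $\ell(i)$ to $r(i')$, which equals $\ell(i'-d)$ in $M$, and return along the left side. This closed walk winds once around the annulus and has length at most $K=2L+d$. So it contains a separating cycle of length at most $K$.

Each edge of this cycle has a preimage within distance $K$ of $\ell(i)$ in $\sigma'_n$. An edge of $M$ has at most two preimages, and the left side is geodesic. So a given cycle arises from only $O(K)$ values of $i$. It therefore suffices to bound the expected number of separating cycles of length at most $K$.

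Cut $M$ along such a cycle. Then cut each of the two pieces along one of its own shortest separating cycles, and take this last cut as the central face. After rooting, we obtain four tight admissible annuli whose marked faces have bounded degree. They determine $M$ and the cycle up to a bounded number of choices.

By (W) and Lemma 5, the four annuli are encoded by boundedly many irreducible elementary slices of total size $n+O(1)$. By Lemma 7, their total weight is $O(\rho^{-n}n^{-3/2})$. By (4), this is at most a constant times the total weight of the $\gamma$-slices of size $n$. ∎

**Lemma 11.** For fixed $s$, the distances in $G^{[s]}(\sigma_n)$ and in $G_1(\sigma_n)$ differ by $o_P(n^{1/4})$, uniformly over pairs of vertices of $\sigma_n$.

*Proof.* A path in either graph is a sequence of paths in $\sigma_n'$, separated by jumps between identified vertices. Take a geodesic with as few jumps as possible.

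If two consecutive jumps had opposite directions, the segment between them would begin and end on the same side. The sides are geodesic, so the segment could be replaced by the matching portion of the other side, saving two jumps. Hence all jumps have the same direction, and each intermediate segment joins the two sides.

The left endpoints of these segments are distinct, by minimality. So the number of jumps is at most
$$1+\nu_L(\sigma_n)+\operatorname{diam}(\sigma_n')/L.$$

With probability tending to one, $p(\sigma_n)\ge|s|$. In that case each jump of one gluing can be replaced by a path of length at most $3|s|$ in the other. Apply Lemmas 9 and 10, letting $n\to\infty$ and then $L\to\infty$. ∎

A *word model* is one of the following two constructions, with slices chosen proportionally to weight given their total size $n$.

- Fix a word, and wrap it.
- Fix two words of total gaps $-s$ and $s$, with $s>d$. Wrap them, and glue the two central faces together with a fixed rotation. The two outer faces are the marked faces.

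**Corollary 12.** In a word model with giant $\sigma$, there are $O_P(1)$ edges outside $\sigma$. Distances between vertices of $\sigma$ equal those of $G_1(\sigma)$ up to a uniform error $o_P(n^{1/4})$. If there are two marked faces, their distance is $p(\sigma)+o_P(n^{1/4})$.

*Proof.* By Lemma 7 we may fix the rest of the forest. Constants may depend on it. Give the root of $\sigma$ label 0.

By (6), the sides of the concatenation containing $\sigma$ coincide with those of $\sigma$ below some constant height. The other edges of this concatenation are bounded in number and lie at bounded distance from the base of $\sigma$. The sides of the concatenation are geodesic, so these edges meet the sides of $\sigma$ only above some constant height.

The wrap is therefore obtained from some $G^{[s]}(\sigma)$ by a bounded modification near the base. Its central face lies within distance $|s|$ of the apex, and the second wrapped word, if there is one, is a bounded map attached there. These modifications change distances by $O(1)$. Apply Lemma 11. ∎

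## 5. Irreducible maps with two marked faces

Let $F$ be a set of faces of an annulus containing the outer face but not the central one. Its edge boundary $\partial F$ contains a separating cycle. So the sets $F$ minimizing $|\partial F|$ correspond to the shortest separating cycles. We use the standard cut inequalities
$$\begin{aligned}|\partial(F\cap F')|+|\partial(F\cup F')|&\le|\partial F|+|\partial F'|,\\ |\partial(F\setminus F')|+|\partial(F'\setminus F)|&\le|\partial F|+|\partial F'|.\end{aligned}\tag{7}$$
In particular, minimizers are closed under union and intersection.

The next decomposition goes back to [BF] and [BG14, §9].

**Lemma 13.** Fix $j>d$ and $j'\ge d$. Consider irreducible maps with two distinct rooted faces of degrees $j,j'$, chosen proportionally to weight given their number of vertices. This model is a mixture of finitely many word models.

*Proof.* If $j'=d$, these maps are the strictly tight admissible annuli, with $d$ choices for the second root. Apply (W) and Lemma 5.

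If $j'>d$, cut along the boundary of the smallest minimizer $F$. Its length $s$ satisfies $d<s\le j$. This gives a strictly tight and a tight admissible annulus, both of central degree $s$.

Conversely, gluing two such annuli gives an irreducible map by Lemma 4. The seam bounds the smallest minimizer, by (7). Apply (W) and Lemma 5 to both pieces. ∎

The case $j=j'=d$ needs a separate argument. Assume $x_d>0$, so that $d\ge3$. Define three sets of annuli:

- $\mathcal R_n$ consists of the admissible annuli with both marked degrees equal to $d$ and with $n+d$ vertices;
- $\mathcal J_n\subset\mathcal R_n$ consists of the irreducible ones, which have no separating $d$-cycle other than the two marked contours;
- $\mathcal J_n^\circ\subset\mathcal J_n$ consists of those whose marked contours are vertex-disjoint.

We use the same symbols for random elements chosen proportionally to weight.

All elements of $\mathcal R_n$ are tight. So $\mathcal R_n$ is a mixture of the word models in $\{\oplus,1\}^d$, with generating function $R^d$, where $R=1+W_1$. By (P), $n$ ranges over multiples of $q$. The size $n$ is additive when such annuli are stacked.

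**Lemma 14.**

(a) The proportion of the weight of $\mathcal R_n$ carried by $\mathcal J_n$ has a positive limit.

(b) Up to total variation error $o(1)$, the map $\mathcal R_n$ consists of a *core* and $O_P(1)$ further edges placed in the two marked faces of the core. Given its size $n'$, the core has the law of $\mathcal J_{n'}$.

(c) If $[\mathcal R_n]_n\to\mathbf S_1$, then $[\mathcal J_n]_n\to\mathbf S_1$.

*Proof.* *Uniqueness of the core.* Let $F,F'$ be minimizers that are not nested. By (7) and the girth condition, each of $F\setminus F'$ and $F'\setminus F$ is bounded by a non-separating $d$-cycle. So each is a single face. Hence $|F|=|F'|$, and there are also minimizers of cardinalities $|F|\pm1$.

It follows that minimizers of different cardinalities are nested. If two consecutive attained cardinalities differ by more than one, each is attained only once, and the two cycles bound an irreducible annulus. Conversely, any irreducible annulus with at least two unmarked faces lying between two separating $d$-cycles arises in this way. So at most one such annulus contains more than half of all faces. Call it the core.

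*Existence of the core.* Cutting along a separating $d$-cycle gives two annuli, each counted by $R^d$. By Lemma 7, the expected number of such cycles with size at least $K$ on both sides is
$$O\Big(n^{3/2}\sum_{i=K}^{n-K}i^{-3/2}(n-i)^{-3/2}\Big)=O(K^{-1/2}).$$
By (1), size and number of unmarked faces are comparable. So with probability tending to one there is a core, of size $n-O_P(1)$.

The distance between the marked faces of $\mathcal R_n$ tends to infinity in probability, by Corollary 12 and Lemma 9. Hence the two contours of the core are disjoint with probability tending to one. For the same reason, $\mathcal J_n\setminus\mathcal J_n^\circ$ carries a vanishing proportion of the weight of $\mathcal R_n$.

*Converse.* Attach annuli from $\bigcup_i\mathcal R_i$ to the two contours of an element of $\mathcal J^\circ_{n'}$, matching roots with canonically chosen central corners. Two applications of Lemma 4, in its second situation, show that the result is admissible. So the two attached pieces are arbitrary, and together they have generating function $R^{2d}$.

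*Deconvolution.* This step is a discrete analogue of the Tauberian arguments in [Fl, St]. Put $\pi_i=\rho^i[z^i]R^{2d}$. By (P), the series $R(\rho z)^{-2d}$ has absolutely summable coefficients, supported on multiples of $q$. Convolving with them shows that, for any bounded sequence $(b_n)$ indexed by $q\mathbb N$,
$$\sum_{i\le n}\pi_ib_{n-i}\to b\quad\Longrightarrow\quad b_n\to b/R(\rho)^{2d}.\tag{8}$$

Let $r_n$ and $j_n$ be the weights of $\mathcal R_n$ and $\mathcal J_n^\circ$, multiplied by $\rho^nn^{3/2}$. Then $j_n\le r_n\to r_\infty>0$. The core decomposition gives $\sum_i\pi_ij_{n-i}\to r_\infty$. By (8), $j_n$ has a positive limit. This proves (a). It also shows that the laws $\mathcal J_n$ and $\mathcal J_n^\circ$ are at total variation distance $o(1)$, which proves (b).

For (c), let $\varphi$ be a bounded GHP-Lipschitz function with $\mathbb E\varphi(\mathbf S_1)=0$. Put $b_n=j_n\,\mathbb E\varphi([\mathcal J_n^\circ]_n)$. Attaching bounded pieces changes distances by $O(1)$, so
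$$\sum_i\pi_ib_{n-i}=r_n\,\mathbb E\varphi([\mathcal R_n]_n)+o(1)\to0.$$
By (8), $b_n\to0$, which proves (c). ∎

## 6. Identification of the limits

**Proposition 15.** For every $k\ge1$, each subsequential limit $D$ in Lemma 9 equals $D_k$ almost surely.

*Proof for $k=1$.* Put $\psi(x)=1-e^{-x}$ and
$$u_n=\mathbb E\,\psi(D_{n,1}(U,V)),\qquad u=\mathbb E\,\psi(-\min Z).$$
By Lemma 9 and (B1), $\limsup u_n\le u$. We show that $u_n\to u$.

Choose $j$ with $x_j>0$. Let $M_n$ be the model of Lemma 13 with $j'=j$ and $n$ vertices if $j>d$, and let $M_n=\mathcal R_n$ if $j=d$. In both cases it is a finite mixture of word models. At least one component has unbounded size: take the word $1\oplus\dots\oplus$ of length $j$, glued to $\ominus\dots\ominus$ if $j>d$. Restrict $n$ to the residue class of that component, and let $\sigma$ be the giant.

Let $X_n$ be the distance between the two marked faces. Let $X_n'$ be the distance between two distinct faces of degree $j$ chosen uniformly afresh. Divide both by $cn^{1/4}$.

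By Corollary 12 and Lemma 9(a), $\mathbb E\psi(X_n)\to u$. By Proposition 8, the fresh faces lie in blocks of $\sigma$ visited at asymptotically independent uniform times. So Corollary 12 gives
$$\mathbb E\psi(X'_n)=\mathbb E\,u_{|\sigma|}+o(1).$$

If $j>d$, then $X_n$ and $X_n'$ have the same law, since irreducibility and weight do not depend on which faces of degree $j$ are marked. If $j=d$, the same symmetry holds in $\mathcal J_{n'}$, and Lemma 14(b) transfers it to $M_n$ with vanishing error. In both cases $\mathbb E\,u_{|\sigma|}\to u$.

By Lemma 7, $|\sigma|\to\infty$ in probability, and for some fixed $i_0$ the event $|\sigma|=n-i_0$ has probability bounded away from zero. Together with $\limsup u_n\le u$, this forces $u_{n-i_0}\to u$. These indices cover all large sizes of $\gamma$-slices.

Hence $\mathbb E\psi(D(U,V))=\mathbb E\psi(D_1(U,V))$. Since $D\le D_1$ and $\psi$ is strictly increasing, $D=D_1$ almost everywhere. By continuity, they agree everywhere.

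*Proof for $k\ge2$.* Work with almost sure convergence. Write $\bar y\in[0,1]$ for the projection of a point $y$, and let $\theta$ range over the rotations of $\mathbb Z_k$. Both $D$ and $D_k$ are rotation invariant, and
$$\min_\theta D(x,\theta y)=D_1(\bar x,\bar y)=\min_\theta D_k(x,\theta y).\tag{9}$$
The first equality follows from the case $k=1$, because $G_1=G_k/\mathbb Z_k$. The second follows from maximality: the pullback of $D_1$ satisfies conditions 1–3 for $k$, and the right side of (9) is a pseudometric satisfying them for $k=1$.

We claim that every $y$ has a $D$-neighbourhood on which $D(\cdot,y)=D_k(\cdot,y)$.

If $\bar y$ represents a pole of $\mathbf S_1$, then conditions 1 and 3 and (9) give $D_k(y,\theta y)=0$ for all $\theta$. The claim then follows from (9).

Otherwise, we first show that
$$\delta=\min_{\theta\ne\mathrm{id}}D(y,\theta y)>0.$$
If $\delta=0$, there is a path of length $o(n^{1/4})$ in $G_k(\sigma_n)$ from the vertex associated with $y$ to a nontrivial rotation of it. Its projection to the planar map $G_1(\sigma_n)$ is a closed walk with nonzero winding number. So it meets every path from the base to the apex.

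On the other hand, by (B2) some path in $\mathbf S_1$ joins the two poles at positive distance from $\bar y$. Choose finitely many closely spaced points on it, and join the associated vertices by geodesics in $G_1(\sigma_n)$. For large $n$, this gives a path from the base to the apex that avoids the closed walk, a contradiction.

Now let $D(x,y)<\delta/2$. By (9), some $\theta$ satisfies $D_k(x,\theta y)\le D(x,y)$. Then $D(y,\theta y)\le2D(x,y)<\delta$, so $\theta=\mathrm{id}$. This proves the claim.

The quotient by $D$ is a geodesic space, being a Gromov–Hausdorff limit of rescaled graphs. By compactness, any $D$-geodesic can be subdivided so that, of any two consecutive points, one lies in the above neighbourhood of the other. Summing along the subdivision gives $D_k\le D$. ∎

By Proposition 15, Lemma 9 and Corollary 12, **every word model converges to $\mathbf S_1$.** By Lemma 14(c), so does $\mathcal J_n$.

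### Proof of Theorem 2

Let $\tau$ be the slice associated with $\Sigma_n$ in §2.3. The only rule available at its root is the one-part composition $(\eta)$. So $\tau$ is a $\gamma$-slice $\sigma$ with its base moved, and $\sigma$ has the law of $\sigma_{n-\eta}$.

We have $\operatorname{rad}\Sigma_n=p(\sigma)+1$. Up to bounded modifications near the bases, the maps $\Sigma_n$, $\Sigma_n/\mathbb Z_k$ and $\Phi(\Sigma_n)$ are respectively $G_k(\sigma)$, $G_1(\sigma)$ and $G^{[-d]}(\sigma)$.

Lemma 11 gives the distortion bound. Lemma 9 and Proposition 15 give the convergence of each coordinate jointly with $(\mathbf e,Z)$. All the limits are functions of this pair, so the convergence is joint. ∎

### Proof of Theorem 3

Consider first the weighted model with a second root corner, lying in a face other than the root face. Split according to the degrees of the two rooted faces. By Lemma 13, this model is a mixture of finitely many word models and, possibly, $\mathcal J_{n-d}$. It therefore converges to $\mathbf S_1$.

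In every component, the number of corners divided by $n$ tends in probability to the same constant $\sum_jj\phi_j/m$. For word models this follows from Lemma 7 and Proposition 8. For $\mathcal J_{n-d}$ it then follows from Lemma 14(a).

The law of $M_n$ is obtained by forgetting the second root and reweighting by
$$\frac{n}{\#\{\text{corners outside the root face}\}}.$$
This factor is bounded, because a map with $n$ vertices has at least $2n-2$ corners. It converges in probability to a positive constant. So the reweighting changes the law by $o(1)$ in total variation. The argument applies equally when the root face has a fixed degree greater than $d$. ∎

## References

- **[AA17]** L. Addario-Berry, M. Albenque, *The scaling limit of random simple triangulations and random simple quadrangulations*, Ann. Probab. 45 (2017).
- **[AA21]** L. Addario-Berry, M. Albenque, *Convergence of non-bipartite maps via symmetrization of labeled trees*, Ann. H. Lebesgue 4 (2021).
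- **[ADGM]** L. Addario-Berry, S. Donderwinkel, C. Goldschmidt, R. Mitchell, *Discrete snakes with globally centered displacements*, arXiv:2505.21823.
- **[AFP]** M. Albenque, É. Fusy, D. Poulalhon, *On symmetric quadrangulations and triangulations*, European J. Combin. 35 (2014); arXiv:1103.3657.
- **[BF]** O. Bernardi, É. Fusy, *Unified bijections for maps with prescribed degrees and girth*, J. Combin. Theory Ser. A 119 (2012).
- **[BG12]** J. Bouttier, E. Guitter, *Planar maps and continued fractions*, Comm. Math. Phys. 309 (2012).
- **[BG14]** J. Bouttier, E. Guitter, *On irreducible maps and slices*, Combin. Probab. Comput. 23 (2014); arXiv:1303.3728.
- **[BGM]** J. Bouttier, E. Guitter, H. Manet, *Enumeration of planar bipartite tight irreducible maps*, arXiv:2410.08802.
- **[BM]** J. Bettinelli, G. Miermont, *Compact Brownian surfaces II. Orientable surfaces*, arXiv:2212.12511.
- **[Bo]** J. Bouttier, *Planar maps and random partitions*, arXiv:1912.06855.
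- **[Fl]** W. Fleurat, *A Tauberian approach to metric scaling limits of random discrete structures, with an application to random planar maps*, arXiv:2510.05078.
- **[FS]** P. Flajolet, R. Sedgewick, *Analytic Combinatorics*, Cambridge University Press, 2009.
- **[Ko]** I. Kortchemski, *Invariance principles for Galton–Watson trees conditioned on the number of leaves*, Stochastic Process. Appl. 122 (2012).
- **[LG07]** J.-F. Le Gall, *The topological structure of scaling limits of large planar maps*, Invent. Math. 169 (2007).
- **[LG13]** J.-F. Le Gall, *Uniqueness and universality of the Brownian map*, Ann. Probab. 41 (2013).
- **[LP]** J.-F. Le Gall, F. Paulin, *Scaling limits of bipartite planar maps are homeomorphic to the 2-sphere*, Geom. Funct. Anal. 18 (2008).
- **[Mi]** G. Miermont, *The Brownian map is the scaling limit of uniform random plane quadrangulations*, Acta Math. 210 (2013).
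- **[St]** B. Stufler, *Non-bijective scaling limits and phase transitions of planar maps*, arXiv:2608.21063.
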